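\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\sset{\subseteq}
\def\dan{\dim_{\rm AN}}
\def\vcd{\mathop{\rm vcd}\nolimits}
\def\cd{\mathop{\rm cd}\nolimits}
\def\asdim{\mathop{\rm asdim}\nolimits}
\def\bd{\partial}
\def\Tbar{\overline{\Theta}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{The Assouad--Nagata Dimension of Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Assouad--Nagata dimension of a finitely generated
Coxeter group equals its virtual cohomological dimension.  The same
holds for every subgroup that acts cocompactly on the dual complex of
a convex union of faces of the Tits cone.  This determines the
large-scale Assouad--Nagata dimension of all buildings, of virtually
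compact special groups, and of normalizers of finite parabolic
subgroups.
\end{abstract}

\maketitle

Suppose $W$ is a finitely generated Coxeter group.  Its (asymptotic)
Assouad--Nagata dimension $\dan W$ is the least $n$ for which there is
a constant $C$ with the following property.  For every $s\geq1$, one
can cover $W$ by sets of diameter at most $Cs$, so that no set of
diameter at most $s$ meets more than $n+1$ of them.  Allowing any
function of $s$ in place of $Cs$ gives the asymptotic dimension.  The
linear bound is a real restriction: there are finitely generated
groups with $\asdim$ finite and $\dan$ infinite \cite{No}.

It is known that $\vcd W\leq\asdim W\leq\dan W<\infty$.  The first
inequality is Dranishnikov's \cite{D1}, and the last comes from an
embedding of $W$ in a product of trees \cite{DJ}.  The three
dimensions agree when $W$ is affine, and by \cite{BM,BDS} when it is
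word-hyperbolic.  Dranishnikov \cite{D2} bounded $\asdim W$ by the
dimension of the Davis complex in the right-angled case, and
Tselekidis \cite{T1,T2} gave further bounds on $\asdim W$.  Dymara and
Schick \cite{DS} asked whether $\asdim W=\vcd W$.  We settle the
stronger, linearly controlled form of their question:
theorem~\ref{thm-main} says that $\dan W=\vcd W$ for every $W$.  It
also applies to many subgroups of $W$, and together with a recent
result in \cite{BCGO} it computes $\dan$ for every building
(theorem~\ref{thm-examples}).

Our use of dual complexes follows Allcock's work \cite{Al} on normalizers
of parabolic subgroups, which builds on Borcherds \cite{Bo}.  Allcock
studies the pointwise stabilizer of a set of roots through convex
pieces of the Tits cone and their contractible dual complexes.  Similar
stabilizers appear here, for sets of roots that need not be spherical.  We show
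(lemma~\ref{lem-escape}) that a cycle of top degree must run a long
way along any set of mirrors whose roots have infinite stabilizer.
This lets us move the top cohomology onto a very sparse set of cells.
The passage from cohomology to coverings, through bounded integer
cochains, adapts Dranishnikov's method in \cite{D1}.  Keeping only a
sparse family of walls is a device used by Wright \cite{Wr} for cube
complexes.

\bigskip
Our references for Coxeter groups are \cite{Da,Hu}.  Let $(W,\Pi)$ be
a Coxeter system with $\Pi$ finite, $V_\Pi$ its geometric
representation, and $K\sset V_\Pi^*$ the interior of the Tits cone.
So $K$ is convex and $W$ acts on it properly.  The mirrors, meaning
the fixed sets in $K$ of the reflections, are locally finite and
divide $K$ into relatively open convex faces.

Fix a nonempty convex set $U\sset K$ which is a union of faces and is
open in its linear span.  A {\it wall\/} is a mirror that meets $U$
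without containing it, and a {\it chamber\/} is a face that is open in
$U$.  The dual complex $X$ is a regular cell complex with one $i$-cell
for each face of codimension~$i$ in $U$.  Its vertex set $X^0$ is the
set of chambers.  If $U=K$ then $X$ is the Davis complex.  If
$\Omega\sset U$ is open and a union of faces, then the cells dual to
these faces form a subcomplex, onto which $\Omega$
deformation-retracts.  As in \cite{Al}, this subcomplex is
contractible whenever $\Omega$ is convex and nonempty.  In particular
$X$ is contractible.

\begin{theorem}
\label{thm-main}
Suppose $\Gamma\sset W$ preserves $U$ and has finitely many orbits on
the faces in $U$.  Then $\dan\Gamma=\vcd\Gamma$.  In particular,
$$
\dan W=\vcd W.
$$
\end{theorem}

Before the proof we fix some conventions.  Let $W_0$ be a torsion-free
normal subgroup of finite index in $W$.  Replacing $\Gamma$ by
$\Gamma\cap W_0$, we suppose that $\Gamma$ acts freely on the cells of
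$X$.  Let $d(x,y)$ be the number of walls separating chambers $x$ and
$y$.  This metric is bi-Lipschitz to the edge-path metric, so $X^0$ is
quasi-isometric to $\Gamma$.  We choose one vertex of each cell, and
use it whenever we treat the cell as a point of $X^0$.  The constants
implied by $O(\,\cdot\,)$ never depend on the scales $s$ and $R$ below.

The {\it type\/} of a mirror is its $W_0$-orbit, and $N$ is the number
of types.  Distinct mirrors of the same type are disjoint: the product
of their reflections is a nontrivial element of $W_0$, so it fixes no
point of $K$.  Therefore the walls of each type are dual to a tree,
and $X^0$ embeds isometrically in a product of $N$ trees with the
$\ell^1$ metric.  Such a product has $\dan\leq N$ by \cite{LS}.  We
will also use the following from \cite[prop.~2.5]{LS}.  If $\dan
X^0\leq n$, then for each $s\geq1$ there is a cover by sets of
diameter $O(s)$, colored with $n+1$ colors, in which distinct sets of
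the same color are more than $s$ apart.

Let $D_*$ be the cellular chain complex of $X$.  Let $C_*$ be the
oriented chain complex of the full simplex on $X^0$, so $C_i$ is
spanned by the simplices $x_0\wedge\dots\wedge x_i$.  Both complexes
are acyclic, and we write $\|\cdot\|$ for their $\ell^1$ norms.
Cochains are homomorphisms on chains, so the coboundary of $b$ is
$b\bd$.  By repeated coning we get a $\Gamma$-equivariant chain map
$\iota:D_*\to C_*$ which is the identity on vertices and sends each
cell to a chain on its own vertices.

Convexity gives a chain map $\theta:C_*\to D_*$ the other way.  Choose
a point $\hat x$ in each chamber $x$, generically, so that any $j$ or
fewer of them are linearly independent modulo the span of any face of
codimension~$j$.  For $\sigma=x_0\wedge\dots\wedge x_i$ let
$\hat\sigma$ be the linear simplex with vertices $\hat x_0,\dots,\hat
x_i$.  It lies in the union $U^i$ of the faces of codimension at most
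$i$, and its boundary lies in $U^{i-1}$.  We define $\theta\sigma$ to
be its class in $H_i(U^i,U^{i-1})=D_i$.  The coefficients of
$\theta\sigma$ are the intersection numbers of $\hat\sigma$ with the
faces of codimension~$i$.

Now $\hat\sigma$ meets the span of such a face at most once, and
transversely.  If $\sigma$ has diameter at most $R$, then at most $iR$
walls meet $\hat\sigma$, and each of these spans is cut out by $i$ of
them.  So
\begin{equation}
\label{eq-theta}
\text{$\theta\sigma$ has coefficients in $\{0,\pm1\}$, and
$\|\theta\sigma\|=O(R^i)$.}
\end{equation}
Also, each cell in $\theta\sigma$ has a vertex $y$ which, as a
chamber, meets $\hat\sigma$.  To find it, move slightly from the
intersection point toward $\hat x_0$.  This $y$ is within $iR$ of
every vertex of $\sigma$.

\begin{proof}[Proof of theorem~\ref{thm-main}]
Let $n=\dan X^0$.  First we recall why $\cd\Gamma\leq n$.  Partition
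$X^0$ into uniformly bounded sets, so that the vertices of each cell
lie in at most $n+1$ of them.  Collapse each set to one of its points.
Composing this with $\iota$ and $\theta$ gives a chain map $D_*\to
D_*$ that vanishes in degrees above $n$ and moves cells a bounded
distance.  Since $X$ is contractible and cocompact, it is homotopic to
the identity by a homotopy that moves cells a bounded distance.  So
$H^i(\Gamma;\Z\Gamma)=H^i_c(X)$ vanishes for $i>n$, and
$\cd\Gamma\leq n$ by \cite[VIII.6.7]{Br}.

The theorem is trivial if $\Gamma=1$.  So suppose for a contradiction
that $n=k+1$ with $k\geq\cd\Gamma\geq1$.  Let $\beta$ be the constant
in lemma~\ref{lem-primitive} below.  We will specify $\epsilon\in(0,1)$
in terms of $n$ and $\beta$ only.

Given $s\geq1$, cover $X^0$ by nonempty sets $B_v$ of diameter $O(s)$,
at most $n+1$ of which meet any ball of radius $s/\epsilon$.
Normalize the functions $\max\{0,s/\epsilon-d(x,B_v)\}$ to get a
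partition of unity $(\phi_v)$.  This is a map $\phi$ from $X^0$ to the
nerve $Y$ of their supports, which has dimension at most $n$.  It
satisfies
\begin{equation}
\label{eq-phi}
\|\phi(x)-\phi(y)\|\leq4(n+1)\epsilon
\quad\text{when $d(x,y)\leq s$.}
\end{equation}
Choose $x_v\in B_v$, and a positive integer $R=O(s)$ such that
$d(x,x_v)\leq R/2$ whenever $\phi_v(x)>0$.

Next take a second cover of $X^0$, by sets of diameter $O(s)$ with
colors $0,\dots,n$, such that distinct sets of the same color are more
than $2(\beta+1)R+s$ apart.  Let $p(x)$ be the color of some set
containing $x$.  We regard the colors as the vertices of an oriented
$n$-simplex $\Delta$, and let $c:C_n\to\Z$ be the pullback under $p$
of its orientation cocycle.  So $c$ is $\pm1$ on the simplices showing
all $n+1$ colors, and $0$ on the rest.  Lemma~\ref{lem-primitive}
gives a cochain $b$ with $b\bd=c$.  We pull $b$ and $c$ back to $Y$
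along $v\mapsto x_v$.  Then $|b|\leq\beta$ on $Y$.

Let $q:Y\to\Delta$ be the simplicial map $v\mapsto p(x_v)$.  It sends
the $k$-skeleton into the $k$-sphere $\bd\Delta$, and has degree
$c(\tau)$ on the boundary of each $n$-simplex $\tau$.  Alter it in the
interior of each $k$-simplex $\sigma$ with $b(\sigma)\neq0$, by adding
a sphere of degree $-b(\sigma)$.  Now the degree on every $\bd\tau$ is
$0$, so the altered map extends to $f:Y\to\bd\Delta$.  If $b$ vanishes
on all facets of $\tau$, then $c(\tau)=0$, and we take $f=q$ on
$\tau$.

Order the vertices of $Y$.  We may make these choices on each simplex
depend only on the colors of its ordered vertices and the values of
$b$ on its $k$-faces.  Then only finitely many maps of simplices
occur, from a list depending only on $n$ and $\beta$.  Two points of
$Y$ at $\ell^1$ distance $\delta<2$ are each within $\delta$ of a
point in a common face of their simplices, namely their normalized
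coordinatewise minimum.  So $f$ has a modulus of continuity depending
only on $n$ and $\beta$.  By \eqref{eq-phi} we may fix $\epsilon$ so
that each barycentric coordinate of $f\phi$ varies by less than
$1/(n+1)$ between points at distance at most $s$.

Let $p'(x)$ be a color at which $f\phi(x)$ has its largest coordinate.
Every point of $\bd\Delta$ has a zero coordinate, so $p'$ omits a
color on every set of diameter at most $s$.  We claim that $p$ takes
the value $p'(x)$ somewhere within $(\beta+1)R$ of $x$.  If $f=q$ on
the smallest simplex containing $\phi(x)$, then $p'(x)=p(x_v)$ for one
of its vertices $v$.  Otherwise $b$ is nonzero on one of its
$k$-faces, and then lemma~\ref{lem-primitive} shows that $p$ takes
every value within $(\beta+1)R$ of $x$.  This proves the claim.

Assign each $x$ to a member of the second cover that has color $p'(x)$
and is within $(\beta+1)R$ of $x$.  This partitions $X^0$ into sets of
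diameter $O(s)$.  A set of diameter at most $s$ meets at most one part
of each color, and misses some color.  So $\dan X^0\leq n-1$, a
contradiction.
\end{proof}

\begin{lemma}
\label{lem-primitive}
Suppose $k\geq\cd\Gamma\geq1$.  There is a constant $\beta$ with the
following property.  For every positive integer $R$ and every cocycle
$c:C_{k+1}\to\Z$ with values $0,\pm1$ on simplices, there is a cochain
$b:C_k\to\Z$ with $b\bd=c$, such that for each $k$-simplex $\sigma$ of
diameter at most $R$:
\begin{enumerate}
\item[(a)] $|b(\sigma)|\leq\beta$;
\item[(b)] $b(\sigma)=0$ unless $c$ is nonzero on a simplex whose
vertices are all within $\beta R$ of $\sigma$.
\end{enumerate}
\end{lemma}

We fix $k$ from now on.  The hypothesis on it is used only as follows.
The $\Z\Gamma$-module $\bd D_k$ is projective \cite[VIII.2.1]{Br}, so
$\bd:D_k\to\bd D_k$ has an equivariant section.  Composing $\bd$ with
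it gives an equivariant map $\pi:D_k\to D_k$ satisfying
$$
\bd\pi=\bd,\qquad\pi\bd=0,\qquad\pi^2=\pi.
$$
Choose a positive integer $\kappa$ such that no face lies in more than
$\kappa$ walls, and such that for each $k$-cell $e$, the cells in $\pi
e$ are within $\kappa$ of $e$.  Then any two vertices of a cell are
within $\kappa$ of each other.  The matrix of $\pi$ has bounded
entries, with boundedly many nonzero ones in each row and column.  In
particular $\pi$ acts on infinite chains.

We write $e^*$ for the cochain giving the coefficient of $e$.  Then
$e^*\pi$ is a cocycle supported within $\kappa$ of $e$.  By a {\it
reduced chain\/} we mean a possibly infinite $k$-chain $\zeta$ of $X$,
with coefficients in $\Q/\Z$, such that $\pi\zeta=\zeta$.

\begin{proof}[Proof of lemma~\ref{lem-primitive}]
We will build an integer solution $b_0$ and a bounded real solution
$b_1$, and then round their difference.

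Order $X^0$ and write $x_\sigma$ for the first vertex of a simplex
$\sigma$.  If $\xi$ is a cycle of positive degree in $C_*$ then
$\bd(x\wedge\xi)=\xi$.  So setting $G=0$ on $C_0$ and
$$
G\sigma=x_\sigma\wedge(\sigma-\iota\theta\sigma-G\bd\sigma)
$$
defines inductively a homotopy with $\bd G+G\bd=1-\iota\theta$.  For
$k$-simplices we also define
$$
S\sigma=x_\sigma\wedge(\sigma-\iota\pi\theta\sigma-G\bd\sigma).
$$
The term in parentheses is a cycle because $\bd\pi=\bd$.  So $\bd
S=1-\iota\pi\theta-G\bd$, and then $\pi\bd=0$ gives $\bd S\bd=\bd$.
As $C_*$ is acyclic, every $(k+1)$-cocycle $c'$ satisfies
$c'S\bd=c'$.  We take $b_0=cS$.

For $b_1$ we use an averaging operator.  Fix a chamber $o$.  The {\it
far side\/} of a wall is its open side in $K$ not containing $o$, and
a chamber there is {\it beyond\/} the wall.  Write $h\preceq h'$ if the
far side of $h$ contains that of $h'$.  The {\it level\/} of $h$ is
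the number of walls $h'\prec h$ of the same type.  The walls of one
type that a given chamber is beyond are totally ordered, with levels
$0,1,2,\dots$.  So the walls of one type that separate two chambers
form two {\it runs\/} of consecutive levels, either possibly empty.
Each of the two chambers is beyond one run and not the other.

For each $j\in\Z/R$, call two chambers equivalent if no wall of level
$j$ mod~$R$ separates them.  The classes have diameter less than
$2NR$.  Choose a representative of each class, and let $\mu_x\in
C_0\otimes\R$ be the average over $j$ of the representative of $x$.
This is a probability measure supported within $2NR$ of $x$, and
$\|\mu_x-\mu_y\|\leq2d(x,y)/R$.  For $x_0<\dots<x_i$ define
\begin{align*}
A(x_0\wedge\dots\wedge x_i)&=\mu_{x_0}\wedge\dots\wedge\mu_{x_i},\\
P(x_0\wedge\dots\wedge x_i)&=\sum_{j=0}^i(-1)^j
\mu_{x_0}\wedge\dots\wedge\mu_{x_j}\wedge x_j\wedge\dots\wedge x_i.
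\end{align*}
Then $A$ is a chain map of $C_*\otimes\R$, and $\bd P+P\bd=1-A$.
Therefore $b_1=cP+cAS$ satisfies $b_1\bd=c$.

Subtracting $\mu_{x_0}$ from the other factors shows that
$\|A\sigma\|\leq(2\kappa/R)^i$ for an $i$-simplex of diameter at most
$\kappa$.  So $\|A\iota\xi\|=O(R^{-i}\|\xi\|)$ for $\xi\in D_i$.  Now
suppose $\sigma$ has diameter at most $R$.  By \eqref{eq-theta},
$\|A\iota\theta\sigma\|=O(1)$, and likewise
$\|A\iota\pi\theta\sigma\|=O(1)$ in degree $k$.  Also $\|A\sigma\|\leq1$,
and $\|A(x\wedge\xi)\|\leq\|A\xi\|$ for all $x$ and $\xi$.  By induction
on the degree, $\|AG\sigma\|=O(1)$, and hence $\|AS\sigma\|=O(1)$.
Since $\|P\sigma\|\leq k+1$, we conclude that $b_1=O(1)$ on
$k$-simplices of diameter at most $R$.

To round the cocycle $u=b_0-b_1$ we use the set $Z$ and the constant
$\lambda$ from lemma~\ref{lem-sparse} below.  We claim that for each
$k$-cell $e$ we have
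\begin{equation}
\label{eq-move}
e^*\pi=w_e\pi+y_e\bd
\end{equation}
for some integer cochains $w_e$ and $y_e$ supported within $\lambda R$
of $e$, with $w_e$ supported on $Z$.  If not, some homomorphism from
the finitely supported integer $k$-cochains to $\Q/\Z$ kills all
possible right sides but not $e^*\pi$.  It is evaluation on a possibly
infinite chain $\zeta_0$.  Then $\zeta=\pi\zeta_0$ is a reduced chain
with $e$ in its support.  Within $\lambda R$ of $e$, its boundary
vanishes and its support misses $Z$.  This contradicts
lemma~\ref{lem-sparse}(b).

Since $u\iota$ is a cocycle, $u\iota=u\iota\pi=\sum_eu(\iota
e)\,e^*\pi$.  Substituting \eqref{eq-move} and using
$u=u\iota\theta+uG\bd$ gives $u=w\pi\theta+y\bd$, where
$$
w=\sum_eu(\iota e)\,w_e
\qquad\text{and}\qquad
y=uG+\sum_eu(\iota e)\,y_e\theta.
$$
These sums are locally finite, and $w$ is supported on $Z$.  Write
$[\,\cdot\,]$ for rounding the values of a cochain toward $0$, and set
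\begin{align*}
b&=b_0-[w]\pi\theta-[y]\bd\\
&=b_1+(w-[w])\pi\theta+(y-[y])\bd.
\end{align*}
The first line shows that $b$ is integral and $b\bd=c$.  Each term in
the second line is $O(1)$ on a simplex $\sigma$ of diameter at most
$R$.  For the middle term this holds because $\pi\theta\sigma$ has
bounded coefficients by \eqref{eq-theta}, and involves $O(1)$ cells of
$Z$ by lemma~\ref{lem-sparse}(a).  This proves (a).

Finally, all the operators we used move cells, and simplices of
diameter $O(R)$, a distance $O(R)$.  The supports of $w_e$ and $y_e$
are within $\lambda R$ of $e$, and rounding preserves zeros.  This
proves (b) for $\beta$ large enough.
\end{proof}

\begin{lemma}
\label{lem-sparse}
There is a constant $\lambda$ such that for every positive integer $R$
there is a set $Z$ of $k$-cells with the following properties.
\begin{enumerate}
\item[(a)] If $\sigma$ is a $k$-simplex of diameter at most $R$, then
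only $O(1)$ cells of $Z$ occur in $\pi\theta\sigma$.
\item[(b)] If $e$ is in the support of a reduced chain $\zeta$, and
$\bd\zeta$ vanishes within $\lambda R$ of $e$, then the support of
$\zeta$ contains a cell of $Z$ within $\lambda R$ of $e$.
\end{enumerate}
\end{lemma}

For a set $\Theta$ of walls, let $\Gamma_\Theta$ be the subgroup of
$\Gamma$ fixing each of their roots.  Let $\Tbar$ be the set of walls
whose roots lie in the span of these roots, and let $d_\Theta(x,y)$ be
the number of walls in $\Tbar$ separating $x$ from $y$.  Note that
$\Gamma_\Theta$ preserves each side of each wall in $\Tbar$.

We will need a finiteness theorem of Fu \cite{Fu}, extending one of
Brink and Howlett \cite{BH}: for each $a$, only finitely many positive
roots dominate fewer than $a$ other positive roots.  Geometrically,
only finitely many mirrors are separated from a given chamber of $K$
by fewer than $a$ mirrors.  The same follows for our walls and
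chambers, since a chamber of $U$ is a face of a chamber of $K$ and
lies in only finitely many mirrors.

\begin{proof}[Proof of lemma~\ref{lem-sparse}]
Call a wall {\it marked\/} if its level is divisible by $R$.  Let
$t(x,h)$ be the number of walls $h'\succeq h$ that $x$ is beyond.  It
is positive just if $x$ is beyond $h$, and
$|t(x,h)-t(y,h)|\leq d(x,y)$.  If $x$ is beyond $h$, then the walls
counted are $h$ and those separating $x$ from $h$.  Set
$$
M=2\kappa+1+3\kappa|\Pi|,\qquad
L=6\kappa+N(1+M|\Pi|),\qquad
a_j=j(L+2\kappa),
$$
and $a=a_{|\Pi|}$.  For a $k$-cell $e$, let $\Theta(e)$ be the set of
walls $m$ such that
$$
\text{$t(e,m)>2\kappa$, and $t(e,h)\leq a$ for some marked wall
$h\preceq m$.}
$$
We define $Z$ as the set of $k$-cells $e$ with $\Gamma_{\Theta(e)}=1$.

(a) Suppose $e$ occurs in $\pi\theta\sigma$, and $m$ and $h$ are as
just displayed.  Some chamber meeting $\hat\sigma$ is within $2\kappa$
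of $e$, and is therefore beyond $m$.  By convexity some vertex $x$ of
$\sigma$ is beyond $m$.  Then $0<t(x,h)\leq a+2\kappa+kR$.  So $h$ is
among the last $O(R)$ walls of its type that $x$ is beyond.  Since $h$
is marked, this leaves $O(1)$ possibilities for it.

Given $x$ and $h$, the walls $m'\succeq h$ of one type that $x$ is
beyond are totally ordered.  Our $m$ is among the first $a$ of its
type, because $e$ is beyond it and all the earlier ones.  So
$\Theta(e)$ lies in a set of $O(1)$ walls that depends only on
$\sigma$.

It remains to bound the number of $e\in Z$ with a given set
$\Theta=\Theta(e)$.  The chosen vertex of $e$ is $gz$, where
$g\in\Gamma$ and $z$ is one of finitely many orbit representatives.
Each wall of $g^{-1}\Theta$ is separated from $z$ by fewer than $a$
walls.  By Fu's theorem there are $O(1)$ possibilities for the
restriction of $g^{-1}$ to the roots of $\Theta$.  This restriction
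determines $g$, because $\Gamma_\Theta=1$.  This proves (a).

(b) We construct cells $e_j$ in the support of $\zeta$, and finite
sets $\Theta_j$ of walls, starting from $e_0=e$ and
$\Theta_0=\emptyset$.  The roots of $\Theta_j$ will span a space of
dimension at least $j$, and every $m\in\Theta_j$ will satisfy:
\begin{enumerate}
\item[(i)] $t(e_j,h_m)\leq a_j$ for some marked wall $h_m\preceq m$;
\item[(ii)] $e_j$ is beyond at least $M-3\kappa j$ walls $m'\succeq m$
that lie in $\Tbar_j$.
\end{enumerate}
We stop when $\Gamma_{\Theta_j}=1$.  This happens by the time
$j=|\Pi|$, since $W$ acts faithfully on $V_\Pi$.  Then (i) and (ii)
give $\Theta_j\sset\Theta(e_j)$, so $e_j\in Z$.  Each step will move a
distance at most $r+2\kappa$, where $r=2N(R+a+L)$, and will only use
the vanishing of $\bd\zeta$ within that distance.  So
$\lambda=|\Pi|\bigl(2N(1+a+L)+2\kappa\bigr)$ will do.

Suppose $\Gamma_{\Theta_j}\neq1$.  Lemma~\ref{lem-escape} below gives
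a path $e_j=f_0,\dots,f_l$ in the support of $\zeta$, with steps of
length at most $2\kappa$, such that $d_{\Theta_j}(f_i,e_j)\leq3\kappa$
for all $i$, and $d(f_l,e_j)>r$.  We end it as soon as the last
condition holds.  The walls separating its ends include a run of
length more than $R+a+L$.  If $h_*$ is the first marked wall in this
run, then $t(\,\cdot\,,h_*)$ is $0$ at one end of the path and at
least $a+L$ at the other.

Let $H$ consist of $h_*$ and the walls $h_m$ for $m\in\Theta_j$.  We
define $e_{j+1}$ as the first cell of the path at which
\begin{equation}
\label{eq-window}
a_j+L\leq t(e_{j+1},h)\leq a_j+L+2\kappa=a_{j+1}
\end{equation}
for some $h\in H$.  A step changes $t$ by at most $2\kappa$, so $t$
cannot jump over this interval.  Applying this to $h_*$ shows that
$e_{j+1}$ exists.  Applying it to $h_m$ shows that the walls of
$\Theta_j$ satisfy (i) at stage $j+1$.  They also satisfy (ii), for
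any $\Theta_{j+1}\supseteq\Theta_j$, since
$d_{\Theta_j}(e_{j+1},e_j)\leq3\kappa$.

Now take $h$ as in \eqref{eq-window}.  At one end of the path
$t(\,\cdot\,,h)\leq a_j$.  So at least $L$ of the walls counted by
$t(e_{j+1},h)$ separate $e_{j+1}$ from that end.  At most $6\kappa$ of
these lie in $\Tbar_j$.  Among the others there are $1+M|\Pi|$ of one
type, say $m_1\prec m_2\prec\cdots$.  Let $E_i$ be the span of the
roots of $\Theta_j\cup\{m_1,\dots,m_i\}$.  These are nonzero subspaces
of $V_\Pi$, so $E_i=E_{i+M}$ for some $i$.  We set
$\Theta_{j+1}=\Theta_j\cup\{m_1,\dots,m_i\}$.  The span has grown
because $m_1\notin\Tbar_j$.  The new walls satisfy (i) because of $h$,
and (ii) because of $m_{i+1},\dots,m_{i+M}$.
\end{proof}

\begin{lemma}
\label{lem-escape}
Suppose $\Theta$ is a set of walls with $\Gamma_\Theta\neq1$.  Suppose
$e$ is in the support of a reduced chain $\zeta$, and $\bd\zeta$
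vanishes within $r+\kappa$ of $e$.  Then there are cells
$e=f_0,\dots,f_l$ in the support of $\zeta$ with
$$
d(f_{i-1},f_i)\leq2\kappa
\quad\text{and}\quad
d_\Theta(f_i,e)\leq3\kappa
\quad\text{for all $i\geq1$,}
$$
and with $d(f_l,e)>r$.
\end{lemma}

\begin{proof}
Let $F$ be the set of cells that can be reached by paths in the
support satisfying the displayed conditions, and suppose that $F$ lies
within $r$ of $e$.  Then the restriction $\zeta'$ of $\zeta$ to $F$ is
a finite chain.  It agrees with $\zeta$ within $\kappa$ of $e$, so the
cocycle $u=e^*\pi$ has $u(\zeta')=u(\zeta)=e^*(\zeta)\neq0$.  Being
torsion-free, $\Gamma_\Theta$ is infinite.  So it contains an element
$g$ that moves $\zeta'$ off the support of $u$, and $u(g\zeta')=0$.

For a cell $f$, consider the open half-spaces that are bounded by
walls in $\Tbar$ and contain the face dual to $f$.  Let $\Omega_f$ be
their intersection with $U$.  It is open, convex, $g$-invariant and a
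union of faces.  So its dual complex $X_f$ is contractible and
contains both $f$ and $gf$.  If $f'$ is a face of $f$ then
$X_{f'}\sset X_f$.  By the acyclic carrier lemma, $1-g=\bd J+J\bd$ for
a chain homotopy $J$ with each $Jf$ supported in $X_f$.  Therefore
$u(J\bd\zeta')\neq0$.

It follows that there is a cell $f$ in the support of $\bd\zeta'$ such
that $X_f$ contains a cell within $\kappa$ of $e$.  A wall in $\Tbar$
that separates two vertices of $X_f$ must contain the face dual to
$f$.  So $d_\Theta(f,e)\leq2\kappa$.  Now $f$ is a face of a cell in
$F$, so it is within $r+\kappa$ of $e$ and does not occur in
$\bd\zeta$.  Hence $f$ is also a face of a cell $e'\notin F$ in the
support of $\zeta$.  But $e'$ is within $2\kappa$ of a cell of $F$,
and $d_\Theta(e',e)\leq3\kappa$.  So $e'\in F$, a contradiction.
\end{proof}

This completes the proof of theorem~\ref{thm-main}.  Allowing $U\neq K$
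lets us treat more groups.  Suppose $J\sset\Pi$ generates a finite
group $W_{\!J}$, with fixed set $J^\perp\sset K$.  Remove from
$J^\perp$ the mirrors of the reflections that fix the roots in $J$,
and choose a component $C^\circ_{\min}$ of what remains.  As in
\cite{Al}, the non-reflection part $\Gamma_{\min}$ of $N_W(W_{\!J})$
consists of the elements of $W$ preserving both $C^\circ_{\min}$ and
the set of roots $J$.

\begin{theorem}
\label{thm-examples}
The equality $\dan\Gamma=\vcd\Gamma$ holds when $\Gamma$ is
$N_W(W_{\!J})$, or $\Gamma_{\min}$, or any virtually compact special
group.  Every building of type $(W,\Pi)$ has $\dan=\vcd W$.
\end{theorem}

\begin{proof}
For the first two groups take $U=J^\perp$ and $U=C^\circ_{\min}$.  Any
face in $J^\perp$ is carried by some $w\in W$ to a face of the
fundamental chamber, and then $w$ carries $J$ into the root system of
a finite standard parabolic subgroup.  There are finitely many
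possibilities for that face and the restriction of $w$ to $J$.  Two
faces with the same data differ by an element fixing $J$ pointwise.
Such an element normalizes $W_{\!J}$, and it preserves $C^\circ_{\min}$
if both faces lie there.  So theorem~\ref{thm-main} applies.

By Haglund and Wise \cite{HW}, a virtually compact special group has a
finite-index subgroup that embeds in a finitely generated right-angled
Coxeter group, acting cocompactly on a convex subcomplex of the Davis
complex.  This subcomplex is an intersection of combinatorial
half-spaces.  So it is dual to the intersection $U$ of the
corresponding open half-spaces of $K$, and theorem~\ref{thm-main}
applies again.

Finally, it is shown in \cite{BCGO} that a building has the same
asymptotic Assouad--Nagata dimension as its Coxeter group.
\end{proof}

\begin{remarks}
{\bf (i)} One can now compute $\dan W$ from the Coxeter diagram.  By
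\cite[cor.~8.5.5]{Da} it is the largest $n$ such that the nerve of $W$,
with some closed simplex (possibly empty) removed, has nonzero reduced
integral cohomology in degree $n-1$.
{\bf (ii)} In particular $\dan W$ is at most the largest rank of a
finite parabolic subgroup.  This extends the bound of \cite{D2} to all
Coxeter groups, with linear control.
{\bf (iii)} Allcock's bound on $\vcd\Gamma_{\min}$ in terms of the
components of $J$ is also a bound on $\dan\Gamma_{\min}$.
\end{remarks}

The set $Z$ has a simple picture when $W$ is a product of two infinite
dihedral groups and $k=2$.  The marked walls form a grid in the plane,
with mesh of order $R$.  The roots of a family of parallel walls are
fixed by the translations along them, so $Z$ consists of cells near
the crossing points of the grid.  The proof of
lemma~\ref{lem-sparse}(b) finds such a cell by walking to a marked
wall and then along it.

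In general a cycle may leave a wall before it meets another marked
one.  In that case the walls that come between the two are added to
$\Theta$ instead.  Either way the span of the roots grows, and this
can happen only $|\Pi|$ times, however large $R$ is.  That is the
source of the linear control.

\end{document}
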